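\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Rs}{{}^*\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\lin}{span}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

\title{The Erd\H os--Purdy problem on congruent simplices\\ in every dimension $d\ge 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Erd\H os and Purdy, and of Agarwal and Sharir, on congruent simplices. For every $d\ge4$, any $n$ points in $\R^d$ span $O(n^{d/2})$ congruent copies of a given simplex if $d$ is even, and $O(n^{d/2-1/6})$ if $d$ is odd. Both exponents are optimal, and the number $k$ of vertices is arbitrary. The previous general bound, due to Frankl and Kupavskii, was $O(n^{5d/8+k/8+\eps})$. We also show that when this order is attained, almost all the copies come from a bounded number of Lenz constructions.

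The main new tool is an incidence bound for points and spheres in which the usual exclusion of $K_{t,t}$ is replaced by a spanning condition on both sides.
\end{abstract}

\section{Introduction}

How often can one configuration occur among $n$ points? For a pair of points this is the unit distance problem of Erd\H os \cite{Er}. In the plane, the conjectured bound $n^{1+o(1)}$ was recently disproved (see \cite{Alon}), and in $\R^3$ Zahl \cite{Zahl} obtained an exponent slightly below $3/2$. From dimension four on, a distance can occur quadratically often, and the interest moves to simplices with more vertices. Let $\mathrm C(d,k,n)$ be the largest number of mutually congruent non-degenerate simplices with $k$ vertices that $n$ points in $\R^d$ can span. Put
\[\beta_d=\frac d2\ \text{ for even }d,\qquad \beta_d=\frac d2-\frac16\ \text{ for odd }d.\]
We state the conjecture in the form given in \cite{FK}.

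\begin{conjecture}[Erd\H os and Purdy \cite{EP}, Agarwal and Sharir \cite{AS}]\label{conj}
If $d\ge4$ and $k\le d$, then $\mathrm C(d,k,n)=O_d(n^{\min\{k,\beta_d\}})$.
\end{conjecture}

The exponent comes from the Lenz construction. Take $\lfloor d/2\rfloor$ mutually orthogonal flats through a point $o$, all of dimension $2$, except for one of dimension $3$ when $d$ is odd. We call this a \emph{Lenz frame} with centre $o$. A set of $n$ unit vectors can contain $\Omega(n)$ orthogonal pairs in the plane, and $\Omega(n^{4/3})$ in $3$-space \cite{EHP}. Choose one vector or an orthogonal pair in each plane, an orthogonal pair in the $3$-flat, and possibly the point $o$. This gives $\Omega_d(n^{\beta_d})$ congruent simplices whenever $d/2\le k\le d$, and also for $k=d+1$ if $d$ is even. For $k<d/2$, single vectors from $k$ of the flats give $\Omega_d(n^k)$.

Agarwal and Sharir \cite{AS} proved the conjecture for $(d,k)=(5,3)$, and up to a factor $n^\eps$ for $d=4,6$ and $k\le d-1$. For tetrahedra in $\R^4$ they obtained $O(n^{20/9+\eps})$. They also reduced the general problem to a family of linear programs. By analysing these, Frankl and Kupavskii \cite{FK} showed that
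\[\mathrm C(d,k,n)=O_{d,\eps}\big(n^{\frac58d+\frac18k+\eps}\big)\qquad(d\ge4,\ k\le d+1).\]
They also settled $(d,k)=(7,4)$ and, up to $n^\eps$, the case $k=\lfloor d/2\rfloor+1$. In the range $k\le d/2$, where the exponent is trivial, precise asymptotics for regular simplices were found by Clemen, Dumitrescu and Liu \cite{CDL} and by Clemen and Liu \cite{CL}.

We prove Conjecture~\ref{conj} in full, and include full-dimensional simplices.

\begin{theorem}\label{main}
For all $d\ge4$ and $k\le d+1$ we have $\mathrm C(d,k,n)=O_d(n^{\beta_d})$.
\end{theorem}

Hence $\mathrm C(d,k,n)=\Theta_d(n^{\min\{k,\beta_d\}})$ for $d\ge4$, except possibly when $d$ is odd and $k=d+1$, where we know no matching construction. For example, the maximum numbers of congruent triangles and of congruent tetrahedra in $\R^4$ are both $\Theta(n^2)$. A copy of a finite pattern is fixed by the image of a spanning simplex, so every pattern has $O_d(n^{\beta_d})$ congruent copies. This is the quantity that arises in exact pattern matching \cite{Brass}.

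The proof also shows that the Lenz construction is the only way to reach the bound. Call a set of labelled copies $(p_1,\dots,p_k)$ of a simplex a \emph{Lenz family} if there is a Lenz frame such that, for each $i$, the vertex $p_i$ stays in one of its flats, at a constant distance from the centre.

\begin{theorem}\label{stab}
For $d\ge4$ and $\eta>0$ there is a $K$ such that the following holds for $n\ge K$. Among the labelled copies of any simplex in any set of $n$ points in $\R^d$, all but at most $\eta n^{\beta_d}$ are covered by $K$ Lenz families.
\end{theorem}

Our arguments use compactness and give no explicit constants.

\medskip
\noindent\textbf{Structure}
\begin{itemize}
\item Section~\ref{tools} collects the results that we quote and outlines the proofs.
\item Section~\ref{red} derives both theorems from a single statement, Proposition~\ref{key}.
\item Section~\ref{lp} proves that proposition for $k\le d-2$.
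\item Section~\ref{inc} contains the incidence bound.
\item Section~\ref{big} applies it to $k=d-1$ and $k=d$.
\item Section~\ref{last} finishes the two borderline cases $k=d=4$ and $k=d=5$.
\end{itemize}

\section{Partitions and cuttings}\label{tools}

A \emph{variety} is the real zero set $Z(g)$ of a polynomial $g$, and its \emph{complexity} is the least degree of such a polynomial. We use basic dimension theory \cite{BCR}, in particular that a proper subvariety of an irreducible variety has smaller dimension. The next theorem is usually stated for sets, but its proof does not need the points to be distinct.

\begin{thm}[Guth and Katz \cite{GK}]\label{GK}
For a finite multiset $X$ in $\R^\lambda$ and $D\ge1$, there is a polynomial $g\ne0$ of degree at most $D$ such that each connected component of $\R^\lambda\setminus Z(g)$ contains $O_\lambda(|X|/D^\lambda)$ elements of $X$.
\end{thm}

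\begin{thm}[Barone and Basu \cite{BB}]\label{BB}
If $W\subseteq\R^d$ is a variety of dimension $\mu$ and complexity at most $e$, and $\deg g\le D$ with $D\ge1$, then $W\setminus Z(g)$ has $O_{d,e}(D^\mu)$ connected components.
\end{thm}

\begin{lemma}\label{part}
Let $V\subseteq\R^d$ be a variety of dimension $\lambda\ge1$, let $X$ be a finite multiset in $V$, and let $D\ge1$. There is a polynomial $g$ of degree at most $D$ with $\dim(V\cap Z(g))<\lambda$ such that the components of $V\setminus Z(g)$ can be grouped into $O_d(D^\lambda)$ cells, each containing $O_d(|X|/D^\lambda)$ elements of $X$. A subvariety of dimension $\mu$ and complexity at most $e$ meets $O_{d,e}(D^\mu)$ cells.
\end{lemma}

\begin{proof}
By Noether normalisation, some linear map $\pi:\R^d\to\R^\lambda$ has finite fibres on $V$. Apply Theorem~\ref{GK} to $\pi(X)$ and pull back the polynomial and the components. Both bounds on numbers of cells follow from Theorem~\ref{BB}.
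\end{proof}

The following theorem is needed only in Section~\ref{last}.

\begin{thm}[Zahl {\cite[Section 3]{Zahl}}]\label{Z}
There is an absolute constant $e_0$ with the following property. Suppose that at most $N$ circles are given in $\R^3$, and that no surface of degree at most $e_0$ contains more than $N^{2/3}$ of them. Then, for any $\eps>0$, they can be split by $O_\eps(N^{4/3+\eps})$ cuts into \emph{pseudo-segments}, that is, open arcs such that any two points lie together on at most one arc.
\end{thm}

\begin{lemma}\label{gram}
Consider $k$-tuples of vectors in $\R^e$ with a prescribed Gram matrix, each vector being taken from a set of size $n$. Their number is $O_k(1)$ for $e\le1$, $O_k(n)$ for $e=2$, and $O_k(n^{4/3})$ for $e=3$.
\end{lemma}

\begin{proof}
A maximal linearly independent subtuple determines the tuple. If it has $e$ vectors, then the others leave at most two choices for the last one. So the only non-trivial case is that of two vectors in $\R^3$. Normalise them, and use that a given distance occurs $O(n^{4/3})$ times among $n$ points of a $2$-sphere \cite{CEGSW}.
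\end{proof}

\subsection{Overview of the proofs}

We show that in a nearly extremal family of simplices some vertex either is a function of the others, or moves on a sphere orthogonal to all the others. Both theorems then follow by induction, with no loss in the exponent.

For $k\le d-2$ we use the divide-and-conquer scheme of \cite{AS}. A greedy argument on the dual of their linear program shows that its value is strictly below $\beta_d$.

For $k\ge d-1$ the value of that program is too large. However, if no vertex is a function of the others, then linear algebra shows that the neighbours of a vertex span enough of the space to locate it. We prove that this suffices for the exponent $2d/(d+1)$, known for $K_{t,t}$-free unit distance graphs \cite{FPSSZ,FK}. A one-sided spanning condition was studied by Elekes and T\'oth \cite{ET}; it leads to an additional term in the bound. We then fix the vertices one at a time, as Frankl and Kupavskii do in the $K_{t,t}$-free case \cite[Theorem 6]{FK}. The resulting exponent is below $\beta_d$ unless $k=d\in\{4,5\}$, when it equals $\beta_d$. We exclude equality by adapting to the $3$-sphere Zahl's idea \cite{Zahl} of cutting the circles in which pairs of spheres meet.

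\section{The reduction and the proofs of Theorems~\ref{main} and~\ref{stab}}\label{red}

\subsection{Notation}

Fix a non-degenerate simplex with vertices labelled by $[k]$ and edge lengths $\ell_{ij}$. A \emph{copy} is a tuple $p=(p_1,\dots,p_k)$ with $\|p_i-p_j\|=\ell_{ij}$. We write $p_S=(p_i)_{i\in S}$, and $S+i$, $S-i$ for adding and removing an index. An \emph{$n$-family} is a set of copies in which each $p_i$ takes at most $n$ values. Let $\psi_{d,k}(n)\ge\mathrm C(d,k,n)$ be the largest size of an $n$-family in $\R^d$, over all simplices. We abbreviate $\beta=\beta_d$.

To avoid a long hierarchy of constants, we use nonstandard analysis. Take a universe containing all the objects under discussion, name all its relations and functions (these are called \emph{standard}), and pass to an elementary extension that is $\kappa$-saturated, with $\kappa$ larger than the number of names. From now on $n$ is an infinite integer, points have coordinates in the real closed field $\Rs$, and families are internal. Varieties are defined by polynomials of \emph{finite} degree over $\Rs$, so they satisfy the descending chain condition. The results of Section~\ref{tools} hold by transfer. Constants in $O$ and $\Omega$ are standard. A subfamily $\G\subseteq\F$ is \emph{large} if $|\G|=\Omega(|\F|)$, and \emph{negligible} otherwise.

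\subsection{The reduction}

\begin{proposition}\label{key}
Let $d\ge4$, and let $\F$ be an $n$-family such that, for some standard $C$,
\begin{equation}\label{ext}
\psi_{d,k}(m)\le C(m/n)^\beta|\F|\qquad\text{for all }1\le m\le n.
\end{equation}
Then there are a large $\G\subseteq\F$ and an $i\in[k]$ for which one of the following holds.
\begin{enumerate}
\item[(a)] No two members of $\G$ have the same face $p_{[k]-i}$.
\item[(b)] There is a sphere $\Gamma$ of dimension at least $1$ such that, for all $p\in\G$, we have $p_i\in\Gamma$, and each $p_j$ with $j\ne i$ is at distance $\ell_{ij}$ from every point of $\Gamma$.
\end{enumerate}
\end{proposition}

The case $m=1$ of \eqref{ext} gives $|\F|=\Omega(n^\beta)$, and so $k\ge2$. For $k=d+1$ a face has at most two extensions, which gives (a). The other values of $k$ occupy Sections~\ref{lp}--\ref{last}.

In case (b), let $o'$ be the centre of $\Gamma$, and let $A$ be the orthogonal complement of $\aff\Gamma$ through $o'$. Then $d':=\dim A\le d-2$, and the vertices $p_j$, $j\ne i$, lie in $A$ at fixed distances from $o'$.

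\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\psi_{d,k}(m)/m^{\beta}$ is unbounded, with first $d\ge4$ and then $k$ minimal. There is an infinite $n$ at which this ratio attains its maximum over $[1,n]$. An $n$-family $\F$ of size $\psi_{d,k}(n)$ then satisfies \eqref{ext}, and $|\F|/n^\beta$ is infinite. Apply Proposition~\ref{key}. In case (a) we have $|\G|\le\psi_{d,k-1}(n)=O(n^\beta)$. In case (b) there are $O(n^{\beta_{d'}})$ faces $p_{[k]-i}$, by minimality if $d'\ge4$ and by Lemma~\ref{gram} otherwise. Since $\beta_{d'}\le\beta-1$, again $|\G|=O(n^\beta)$. So $\G$ is negligible, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stab}]
We start with an observation on a Lenz $n$-family with centre $o$. By Lemma~\ref{gram}, the vertices in a plane of the frame can be chosen in $O(n)$ ways, and those in the $3$-flat in $O(n^{4/3})$ ways. In particular, if the family has $\Omega(n^\beta)$ members, then each flat carries a vertex. Now prescribe also the distances of all vertices from a point $q$. If $q-o$ has a non-zero component in a flat, then the vertices in that flat have prescribed coordinates along this component, and the two bounds drop to $O(1)$ and $O(n)$. Hence the number of such members is $O(n^{\beta-1/3})$ if $q\ne o$, and $O(n^{\beta-4/3})$ if $q$ lies in no flat of the frame.

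We prove by induction on $d+k$ that every $n$-family with $\Omega(n^\beta)$ members has a large Lenz subfamily. By the bound on $\psi_{d,k}$ just proved, it satisfies \eqref{ext}, so Proposition~\ref{key} applies.

In case (a), we may assume by induction that the faces $p_{[k]-i}$ form a Lenz family. By the observation with $q=p_i$, only $O(n\cdot n^{\beta-4/3})$ members have $p_i$ outside all the flats. So $p_i$ stays in one flat for a large subfamily. If $p_j$ is a vertex carried by another flat, then $\|p_i-o\|^2=\ell_{ij}^2-\|p_j-o\|^2$ is constant, as required.

In case (b), there are $O(n^{\beta_{d'}})$ faces, with at most $n$ extensions each. Hence $d'=d-2$, the sphere $\Gamma$ is a circle, and $\Omega(n^{\beta-1})$ faces have $\Omega(n)$ extensions each. If $d'\le3$, then $\G$ is a Lenz family with flats $\aff\Gamma$ and $A$. Otherwise, by induction, $\Omega(n^{\beta-1})$ of these faces form a Lenz family in $A$. Its centre is $o'$, by the observation applied in $A$ with $q=o'$. We add the plane $\aff\Gamma$ to its frame, which completes the induction.

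By saturation, for each $\eta>0$ there is an $\eta'>0$ such that, for all sufficiently large finite $n$, any $\eta n^\beta$ copies on $n$ points include a Lenz family of size at least $\eta'n^\beta$. Remove such families repeatedly. By Theorem~\ref{main}, this stops after $O(1/\eta')$ steps.
\end{proof}

\section{The linear optimisation problem and the case $k\le d-2$}\label{lp}

Suppose that $\F$ is a counterexample to Proposition~\ref{key} with $k\le d-2$. Choose varieties $V_1,\dots,V_k$, minimal under inclusion, such that $\F\cap\prod V_i$ is large. For any proper subvariety of $V_i$, the members of this subfamily with $p_i$ on it form a negligible set. In particular $V_i$ is irreducible. Put $\lambda_i=\dim V_i$.

Define a graph on $[k]$ by writing $i\sim j$ if \emph{not} all pairs in $V_i\times V_j$ are at distance $\ell_{ij}$. For $i\sim j$, the points of $V_j$ at distance $\ell_{ij}$ from all of $V_i$ form a proper subvariety. So there is a large $\G\subseteq\F\cap\prod V_i$ such that
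\begin{equation}\label{drop}
\dim\{z\in V_i:\|z-p_j\|=\ell_{ij}\}<\lambda_i\qquad\text{for all }p\in\G\text{ and }i\sim j.
\end{equation}
The first part of the next lemma is analogous to \cite[Lemma 4]{FK}.

\begin{lemma}\label{geom}
We have $\lambda_i\ge2$ for all $i$. Moreover, let $J\ne\emptyset$ be an independent set, and let $R$ be the set of vertices outside $J$ with no neighbour in $J$. If $|J|+|R|\ge2$, then
\[\sum_{i\in J}(\lambda_i+1)+|R|\le d.\]
\end{lemma}

\begin{proof}
If $\lambda_i=0$, then (a) holds. If $\lambda_i\ge1$ and $i$ is isolated, then (b) holds with the smallest sphere containing $V_i$. If $\lambda_i=1$ and $i\sim j$, then by \eqref{drop} the point $p_j$ leaves $O(1)$ choices for $p_i$, and a large subfamily satisfies (a). Thus $\lambda_i\ge2$.

Each $i\in J$ has a non-neighbour, so $V_i$ lies on a sphere and $\dim\aff V_i\ge\lambda_i+1$. If each of two points $q,q'$ is at a constant distance from the points of $V_i$, then $q-q'$ is orthogonal to $\aff V_i$. Hence the flats $\aff V_i$, $i\in J$, and $A=\aff\bigcup_{j\in R}V_j$ are mutually orthogonal. It remains to show that $\dim A\ge|R|$ when $R\ne\emptyset$.

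If not, then $p_R$ spans $A$ for every $p\in\G$. Let $o$ be the projection to $A$ of a point of some $V_i$, $i\in J$. The distances $\|p_j-o\|$, $j\in R$, are constant. For each $p$, the point $o$ has a non-zero barycentric coordinate at some $p_j$, $j\in R$. Then $o$ and $p_{R-j}$ span $A$, so the distances to these points determine $p_j$. The same $j$ serves for a large subfamily, which therefore satisfies (a).
\end{proof}

Let $\zeta$ be the value of the linear program of Agarwal and Sharir:
\begin{equation}\label{LP}
\min\sum_i\lambda_ix_i\quad\text{subject to}\quad x_i\ge0,\quad\lambda_ix_i+\sum_{j\sim i}x_j\ge1\quad(i\in[k]).
\end{equation}

\begin{lemma}\label{value}
We have $\zeta\le\frac d2-\frac15$.
\end{lemma}

\begin{proof}
By duality, $\zeta=\sum w_i$ for some $w_i\ge0$ with $\lambda_iw_i+\sum_{j\sim i}w_j\le\lambda_i$. As long as a vertex of weight greater than $1/2$ remains, choose a remaining vertex $i$ of largest weight, and remove the \emph{block} consisting of $i$ and its remaining neighbours. The chosen vertices form an independent set $J$. The vertices that are never removed form the set $R$ of Lemma~\ref{geom}, and have weights at most $1/2$.

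Let the block of $i$ have $b_i$ vertices and total weight $W_i$. Then $W_i\le b_iw_i$ and $W_i\le\lambda_i-(\lambda_i-1)w_i$. Since $w_i>1/2$, we get
\[W_i\le\frac{\lambda_i+1}2\qquad\text{and}\qquad W_i\le\frac{b_i\lambda_i}{b_i+\lambda_i-1}.\]
If $J=\emptyset$, then $\zeta\le k/2$. If $[k]$ is a single block, then $\zeta\le\frac{(d-2)d}{2d-3}<\frac d2-\frac14$. Otherwise Lemma~\ref{geom} gives
\[\zeta\le\frac d2-\sum_{i\in J}s_i,\qquad\text{where }s_i=\frac{\lambda_i+1}2-W_i\ge0.\]
Call a block \emph{small} if $b_i\le\lambda_i$. For a small block, $W_i\le\frac{\lambda_i^2}{2\lambda_i-1}$ and so $s_i\ge\frac{\lambda_i-1}{4\lambda_i-2}$. This is at least $1/6$, and at least $1/5$ if $\lambda_i\ge3$. We may therefore assume that there is at most one small block, and that it has $\lambda_i=2$. Its weight is at most $\frac{2b_i}{b_i+1}\le\frac{b_i+1}2$, while every other block has $W_i\le b_i/2$. Hence $\zeta\le\frac{k+1}2\le\frac{d-1}2$.
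\end{proof}

\begin{proof}[Proof of Proposition~\ref{key} for $k\le d-2$]
Let $x$ be an optimal solution of \eqref{LP}, and let $r$ be a large standard number. The implicit constants below do not depend on $r$. Starting from $\G$, we perform $k$ rounds.

In round $i$, let $\mathcal H$ be the current large family, let $Q_j$ be the set of its $j$-th vertices, and put $D=r^{x_i}$. Apply Lemma~\ref{part} to $V_i$ and the multiset $\{p_i:p\in\mathcal H\}$. Only a negligible set of members has $p_i\in Z(g)$. So $\Omega(D^{\lambda_i})$ cells receive $\Omega(|\mathcal H|/D^{\lambda_i})$ members each. A point of $Q_i$ is used in at most one cell. For $j\sim i$, a point of $Q_j$ is used by the members of $O(D^{\lambda_i-1})$ cells, by \eqref{drop}. By Markov's inequality, the members in one of these $\Omega(D^{\lambda_i})$ cells use $O(|Q_i|/D^{\lambda_i})$ points of $Q_i$, and $O(|Q_j|/D)$ points of $Q_j$ for each $j\sim i$. We keep only these members. They still form a large family, because $r$ is standard.

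By the constraints in \eqref{LP}, we end with an $O(n/r)$-family of size $\Omega(r^{-\zeta}|\F|)$. By \eqref{ext}, its size is $O(r^{-\beta}|\F|)$. Since $\zeta<\beta$, this is impossible for large $r$.
\end{proof}

\section{An incidence bound under a spanning condition}\label{inc}

\subsection{Two notions of dimension}

We count with Hrushovski's coarse dimension \cite{Hr}; see Bays and Breuillard \cite{BaBr} for its use in incidence geometry. Lemmas~\ref{chain} and~\ref{copy} are versions of standard facts about it.

An \emph{object} is an element of the extension. We say that $a$ is \emph{determined} by $b$ if $a=f(n,\F,b)$ for a standard function $f$. By the axiom of choice, a solvable first-order condition with parameters $n,\F,b$ has a solution determined by $b$. In particular, if $b$ determines a set of finite size, then it determines each of its elements. Put
\[h(a\mid b)=\inf\{\operatorname{st}\log_n|X|: a\in X,\ X\text{ is hyperfinite and determined by }b\},\]
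where $\operatorname{st}$ is the standard part. We omit $b$ when it is empty. All the values of $h$ that we use are finite.

For a point $x$, let $V(x\mid b)$ be the smallest variety that contains $x$ and is determined by $b$, and let $\dim(x\mid b)$ be its dimension. This variety is irreducible, since a decomposition could be chosen to be determined by $b$. We have $\dim(x\mid b)=0$ exactly when $b$ determines $x$. This implies $h(x\mid b)=0$, but the converse fails.

Everything below remains true if a fixed object, the \emph{base}, is added to all conditions.

\begin{lemma}\label{chain}
We have $h(a,b)=h(b)+h(a\mid b)$.
\end{lemma}

\begin{proof}
Let $b\in Y$ and $a\in X(b)$, where $|X(b)|\le n^q$. Then $(a,b)$ is one of at most $n^q|Y|$ pairs $(a',b')$ with $b'\in Y$, $a'\in X(b')$ and $|X(b')|\le n^q$. Conversely, let $(a,b)\in Z$ and $q<h(a\mid b)$. The fibre of $Z$ over $b$ has at least $n^q$ elements, and at most $|Z|/n^q$ fibres are that large. Now take infima.
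\end{proof}

Thus $h$ obeys the usual rules for entropy. In particular $I(a;b\mid c)=h(a\mid c)-h(a\mid b,c)$ is non-negative and symmetric in $a$ and $b$.

A \emph{sample of $x$ over $b$} is a point $x'$ that lies in every set which contains $x$ and is determined by $b$. Then $(x',b)$ and $(x,b)$ satisfy the same standard relations with $n$ and $\F$, and so have the same values of $h$ and $\dim$. The sample is \emph{independent of $c$} if
\[h(x'\mid b,c)=h(x\mid b)\qquad\text{and}\qquad V(x'\mid b,c)=V(x\mid b).\]

\begin{lemma}\label{copy}
For any $b$ and $c$, there is a sample of $x$ over $b$ that is independent of $c$.
\end{lemma}

\begin{proof}
Otherwise, by saturation, some set $X\ni x$ determined by $b$ is covered by a set $Y$ with $|Y|\le n^q$, where $q<h(x\mid b)$, and a proper subvariety $W$ of $V(x\mid b)$. Here we used that a finite union of proper subvarieties of $V(x\mid b)$ is proper. Once $q$ and the complexity of $W$ are fixed, the existence of such $Y$ and $W$ is a first-order condition. So they can be chosen to be determined by $b$. But then neither can contain $x$.
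\end{proof}

If $\tau$ is determined by $x$, and $x'$ is a sample of $x$ over $(\tau,y)$ independent of $(x,c)$, then
\begin{equation}\label{cost}
I(y;x'\mid x,c)\le h(x\mid\tau)-h(x\mid\tau,y)=I(x;y)-I(y;\tau).
\end{equation}

\subsection{Iterated partitions}

We iterate partitions of constant degree, in the manner of Solymosi and Tao \cite{ST}. Below, $\eps$ is a small positive standard number, and the constants in $O(\eps)$ depend only on $d$.

\begin{lemma}\label{phase}
Let $x$ be a point with $h(x)\le1$, and let $y$ be an object. Put $\lambda=\dim(x)$ and $\mu=\dim(x\mid y)$, and assume that $\lambda\ge1$. There are a real $T\ge0$ and objects $\tau_t$, $0\le t\le T+\eps$, each determined by $x$ and determining the earlier ones, with the following properties.
\begin{enumerate}
\item[(i)] $h(\tau_t)=\lambda t+O(\eps)$ and $h(\tau_t\mid y)\le\mu t+O(\eps)$.
\item[(ii)] The equalities $\dim(x\mid\tau_t)=\lambda$ and $\dim(x\mid\tau_t,y)=\mu$ both hold for $t\le T$, and at least one of them fails for $t=T+\eps$.
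\item[(iii)] If $V(x\mid y)$ is a circle, then $y$ determines a splitting of it into at most $n^{t+O(\eps)}$ points and open arcs such that $y$ and the piece containing $x$ determine $\tau_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $V=V(x)$ and $W=V(x\mid y)$. Choose a set $X\subseteq V$, determined by the base, with $x\in X$ and $|X|\le n^{h(x)+\eps}$. Take a standard $D$ such that $D^\eps$ exceeds both $3$ and the constants of Lemma~\ref{part} for $V$ and $W$. Build a tree with root $X$, determined by the base: apply Lemma~\ref{part} to each node, and let its children be its non-empty intersections with the cells. At depth $j$ there are at most $D^{(\lambda+\eps)j}$ nodes, each of size at most $|X|D^{-(\lambda-\eps)j}$, and at most $D^{(\mu+\eps)j}$ of them meet $W$.

Let $\tau_t$ be the deepest node that contains $x$ and has depth at most $j_t=\lfloor t\log_Dn\rfloor$. Then $h(\tau_t)\le(\lambda+\eps)t$ and $h(\tau_t\mid y)\le(\mu+\eps)t$. If the depth of $\tau_t$ is less than $j_t$, then the polynomial of this node vanishes at $x$, and $\dim(x\mid\tau_t)<\lambda$. Otherwise
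\[0\le h(x\mid\tau_t)\le h(x)+\eps-(\lambda-\eps)t,\]
so that $t\le2$ and $h(\tau_t)\ge\lambda t-3\eps$. Hence the values of $t$ for which both equalities in (ii) hold form a subinterval of $[0,2]$ containing $0$. Choose $T$ in it with $T+\eps$ outside it. This gives (ii) and (i), where for $t>T$ we use $h(\tau_t)\ge h(\tau_T)$.

For (iii), cut the circle once and follow it down the tree. Suppose that the points of $X$ on an arc belong to one node. If the polynomial of that node vanishes on the circle, these points go no deeper. Otherwise cut the arc at the at most $2D$ zeros; each new arc lies in one cell. After $j_t$ levels there are at most $(2D+1)^{j_t}$ arcs and as many cut points.
\end{proof}

We say that $y$ \emph{cuts} $x$ if, for every $\tau$ determined by $x$, the number $\dim(x\mid\tau,y)$ is either zero or smaller than $\dim(x\mid\tau)$.

\begin{lemma}\label{flag}
Suppose that $h(x)\le1$ and that $y$ cuts $x$. Put $\mu=\dim(x\mid y)$. There are objects $\tau^1,\dots,\tau^\mu$ determined by $x$ such that
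\[\dim(x\mid\tau^l,y)\ge l\ \text{ for all }l,\qquad\sum_{l=1}^\mu I(y;\tau^l)\ge h(x\mid y)-O(\eps).\]
\end{lemma}

\begin{proof}
We use induction on $\dim(x)+\mu$. The case $\mu=0$ is trivial. Otherwise $\dim(x)>\mu$. Apply Lemma~\ref{phase} and put $\tau^+=\tau_{T+\eps}$. By (i),
\[I(y;\tau^+)\ge I(y;\tau_T)\ge T-O(\eps),\qquad h(\tau^+\mid y)\le\mu T+O(\eps).\]
By (ii), the induction hypothesis applies over the base $\tau^+$. It gives objects $\rho^1,\dots,\rho^{\mu'}$ with $\mu'\le\mu$. Put $\tau^l=(\tau^+,\rho^l)$ for $l\le\mu'$, and $\tau^l=\tau_T$ for $l>\mu'$. The dimensions are as required, and the sum is at least $\mu T+h(x\mid y,\tau^+)-O(\eps)\ge h(x\mid y)-O(\eps)$.
\end{proof}

\subsection{The bound}

Let $S$ be a set of $s\ge0$ points, and let $x,y$ be two more points, all $s+2$ being affinely independent. Assume that the base determines the points of $S$ and all the mutual distances, and that $h(x),h(y)\le1$. We say that $x$ \emph{locates} $y$ if only finitely many points have the same distances as $y$ from all the points of $S\cup V(x\mid y)$.

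\begin{theorem}\label{pair}
If each of $x,y$ locates the other, then $y$ cuts $x$, and
\[h(x\mid y)+h(y\mid x)\le(d-s-1)\,I(x;y).\]
\end{theorem}

\begin{proof}
Put $\ell=\|x-y\|$. For a variety $W$, let $W^\circ$ be the variety of points at distance $\ell$ from all points of $W$.

Suppose that $y$ does not cut $x$. By irreducibility, $W=V(x\mid\tau)=V(x\mid\tau,y)$ is infinite for some $\tau$ determined by $x$. Then $y\in W^\circ$, and since $x$ determines $W^\circ$, we have $V(y\mid x)\subseteq W^\circ$. So all points of $W$ have the same distances as $x$ from $S\cup V(y\mid x)$. This is impossible, because $y$ locates $x$.

The points with the same distances as $x$ from $S\cup\{y\}$ form a sphere $\Sigma$ of dimension $r=d-s-1$. So $\mu=\dim(x\mid y)\le r$. Take $\tau^1,\dots,\tau^\mu$ from Lemma~\ref{flag}, and let $\tau^l$ be empty for $\mu<l\le r$. Put $x_0=x$. For $l=1,\dots,r$, let $x_l$ be a sample of $x$ over $(\tau^l,y)$, independent of $(x_0,\dots,x_{l-1})$. We claim that
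\begin{equation}\label{down}
\dim(y\mid x_0,\dots,x_l)\le r-l.
\end{equation}

For $l\le\mu$, the points of $S$ and $y,x_0,\dots,x_l$ are affinely independent. Indeed, the affine span of $S,y,x_0,\dots,x_{l-1}$ meets $\Sigma$ in a sphere of dimension $l-1$. The point $x_l\in\Sigma$ has dimension at least $l$ over these points, so it is not on that sphere. Thus $y$ has known distances from the $s+l+1$ affinely independent points of $S\cup\{x_0,\dots,x_l\}$, which gives \eqref{down}.

For $l>\mu$, let $W=V(y\mid x_0,\dots,x_{l-1})$. We may assume that $W$ is infinite. Since $x$ locates $y$, the variety $W^\circ$ does not contain $V(x\mid y)$. By independence, $x_l\notin W^\circ$. So the sphere of radius $\ell$ about $x_l$ meets $W$ in a proper subvariety, which contains $y$. This proves \eqref{down} by induction.

In particular $x_0,\dots,x_r$ determine $y$. By \eqref{cost} and Lemma~\ref{flag},
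\[h(y\mid x)=\sum_{l=1}^rI(y;x_l\mid x_0,\dots,x_{l-1})\le rI(x;y)-h(x\mid y)+O(\eps).\]
It remains to let $\eps\to0$.
\end{proof}

\section{Simplices with $d-1$ or $d$ vertices}\label{big}

Suppose that $\F$ is a counterexample to Proposition~\ref{key} with $k\in\{d-1,d\}$. By saturation, some $p\in\F$ lies in no negligible subfamily determined by the empty object. Fix it. Then
\begin{equation}\label{start}
h(p)\ge\beta,\qquad h(p_i)\le1\ \text{ for all }i.
\end{equation}
Moreover, \emph{no vertex of $p$ is determined by the others}. Indeed, the members with $p_i=f(n,\F,p_{[k]-i})$ satisfy (a), and hence form a negligible subfamily.

Let $S\subset[k]$, and let $i,j\notin S$ be distinct. Call the pair $i,j$ \emph{oblique over $S$} if the orthogonal projection of $p_j$ to $\aff p_{S+i}$ does not lie in $\aff p_S$. This always holds for $S=\emptyset$. Otherwise it says that the components of $p_i$ and $p_j$ orthogonal to $\aff p_S$ are not perpendicular, so it is symmetric in $i$ and $j$. Note that
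\begin{equation}\label{obl}
\text{if $i\in G\subseteq[k]$ and $|G|\ge2$, then some pair $i,j$ with $j\in G$ is oblique over $G-i-j$.}
\end{equation}
Indeed, the projection of $p_i$ to $\aff p_{G-i}$ has a non-zero barycentric coordinate at some $p_j$.

\begin{lemma}\label{rigid}
If $k=d$, or if $i,j$ is oblique over $S$, then $p_j$ locates $p_i$ over the base $p_S$.
\end{lemma}

\begin{proof}
Put $s=|S|$ and $Q=[k]\setminus(S+i)$. Let $\mathbb E$ be the space of vectors orthogonal to $\aff p_{S+i}$, so that $\dim\mathbb E=d-s=|Q|+d-k+1$. For $l\in Q$ write $p_l=f_l+v_l$, with $f_l\in\aff p_{S+i}$ and $v_l\in\mathbb E$. The points $f_l$ are determined by $p_{S+i}$. The vectors $v_l$ are linearly independent; let $N$ be their span.

Let $U$ and $U_l$ be the direction spaces of the affine spans of $V(p_j\mid p_{S+i})$ and $V(p_l\mid p_{[k]-l})$, respectively. They lie in $\mathbb E$, and $U_j\subseteq U$. The space $U_l$ is orthogonal to $v_{l'}$ for all $l'\ne l$. Also $\dim U_l\ge2$, since $V(p_l\mid p_{[k]-l})$ is an infinite subset of a sphere. Let $M$ be the orthogonal complement of $U$ in $\mathbb E$. We claim that
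\begin{equation}\label{alt}
\dim M\le d-k,\qquad\text{or else}\qquad k=d-1\ \text{ and }\ v_j\in U.
\end{equation}

Some non-zero vector of $U_j$ is orthogonal to $v_j$, and hence to $M+N$. Therefore $\dim(M+N)\le|Q|+d-k$, that is,
\[\dim M-\dim(M\cap N)\le d-k.\]
Suppose that $\dim M>d-k$, so that $M\cap N\ne0$. Let $J\ne\emptyset$ consist of those $l$ for which $v_l$ occurs in the expansion of some vector of $M\cap N$. The space $E=M+\lin v_J$ has dimension at most $|J|+d-k$. For $l\in J$ we also have $E=M+\lin v_{J-l}$. So $p_{[k]-l}$ determines $E$, and since $p_l\in f_l+E$, we get $U_l\subseteq E$. Comparing dimensions shows that $k=d-1$ and that
\[E=U_l\oplus\lin v_{J-l}\]
is an orthogonal decomposition for every $l\in J$. The spaces $\lin v_{J-l}$, $l\in J$, have trivial intersection, so the spaces $U_l$, $l\in J$, span $E$. If $j\in J$, then $M\perp U_j$ gives $M\subseteq\lin v_{J-j}$, contrary to the definition of $J$. Hence $j\notin J$. Then $v_j$ is orthogonal to each $U_l$ with $l\in J$, and so to $E\supseteq M$. This proves \eqref{alt}.

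Let $A$ be the affine span of $p_S$ and $V(p_j\mid p_{S+i})$. It suffices to show that $\dim A\ge d-1$ or $p_i\in A$. If $k=d$, then $U=\mathbb E$ and $\dim A\ge(d-s)+(s-1)$. Let $k=d-1$. By obliqueness, $p_S$ and $f_j$ span $\aff p_{S+i}$. If $v_j\in U$, then $f_j\in A$, and so $p_i\in A$. Otherwise $\dim U\ge d-s-1$. The projection of $A$ to the $s$-flat $\aff p_{S+i}$ is onto and collapses $U$, so $\dim A\ge d-1$.
\end{proof}

By Theorem~\ref{pair}, every pair as in Lemma~\ref{rigid} satisfies the two equivalent inequalities
\begin{align}
h(p_i\mid p_{S+j})+h(p_j\mid p_{S+i})&\le(d-|S|-1)\,I(p_i;p_j\mid p_S),\label{A}\\
h(p_i\mid p_S)+h(p_j\mid p_S)&\le(d-|S|+1)\,I(p_i;p_j\mid p_S).\label{B}
\end{align}

\begin{lemma}\label{min}
Every $F\subseteq[k]$ with $|F|=s+1$ contains an $i$ with $h(p_i\mid p_{F-i})\le\frac{d-s}{d+s}$.
\end{lemma}

\begin{proof}
Choose $i\in F$ minimising $u=h(p_i\mid p_{F-i})$. Starting from $G_s=F$, define $G_{r-1}=G_r-j$, where $j$ is given by \eqref{obl} for $i$ and $G_r$. Put $g_r=h(p_i\mid p_{G_r-i})$. Since $h(p_j\mid p_{G_r-j})\ge h(p_j\mid p_{F-j})\ge u$, inequality \eqref{A} gives $g_r+u\le(d-r)(g_{r-1}-g_r)$. Equivalently,
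\[g_{r-1}+u\ge\frac{d-r+1}{d-r}(g_r+u).\]
As $g_0\le1$ and $g_s=u$, we obtain $1+u\ge\frac{d}{d-s}\cdot2u$, which is the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key} for $k\in\{d-1,d\}$]
Put $\varphi(s)=\frac{d-s}{d+s}$. By Lemma~\ref{min}, $h(p)\le\sum_{s=0}^{k-1}\varphi(s)$. In the first three cases we contradict \eqref{start}.

\smallskip
\textbf{Case 1:} $d\ge6$. The function $\varphi$ is convex and decreasing, and $\varphi(1/2)\ge11/13$. Hence
\[h(p)\le1+\int_{1/2}^d\varphi\le1+(2\ln2-1)d-\frac{11}{26}<0.387d+0.577.\]
This is less than $3$ for $d=6$, and less than $d/2-1/6$ for $d\ge7$.

\smallskip
\textbf{Case 2:} $(d,k)=(4,3)$. Here $h(p)\le1+\frac35+\frac13<2$.

\smallskip
\textbf{Case 3:} $(d,k)=(5,4)$. By Lemma~\ref{min} we may label the vertices so that $h(p_4\mid p_1,p_2,p_3)\le1/4$ and the triangle $p_1p_2p_3$ has no right angle at $p_1$. Inequality \eqref{B} with $S=\emptyset$ gives $h(p_j\mid p_1)\le(5-h(p_1))/6$. With $S=\{1\}$ it gives $h(p_2,p_3\mid p_1)\le\frac45\big(h(p_2\mid p_1)+h(p_3\mid p_1)\big)$. Thus
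\[h(p)\le h(p_1)+\frac4{15}\big(5-h(p_1)\big)+\frac14\le\frac{139}{60}<\frac73.\]

\smallskip
\textbf{Case 4:} $k=d\in\{4,5\}$. Now \eqref{B} holds for all pairs. For $S\subsetneq[k]$ put $q=d-|S|+1$ and $m_S=\max_{j\notin S}h(p_j\mid p_S)$. We show by downward induction on $|S|$ that
\begin{equation}\label{third}
h(p\mid p_S)\le\frac{q+1}3\,m_S.
\end{equation}
This is trivial for $|S|=d-1$. For smaller $S$ and any $i\notin S$, inequality \eqref{B} gives $qm_{S+i}\le(q-1)m_S-h(p_i\mid p_S)$, and so
\[h(p\mid p_S)\le h(p_i\mid p_S)+\frac q3m_{S+i}\le\frac23h(p_i\mid p_S)+\frac{q-1}3m_S\le\frac{q+1}3m_S.\]
For $d=4,5$ we have $\beta=(d+2)/3$. So \eqref{start} forces $m_\emptyset=1$ and equality in \eqref{third} for $S=\emptyset$. Equality then propagates to all $S$. For $|S|\le d-2$ and every $i\notin S$, it yields $h(p_i\mid p_S)=m_S>0$ and $m_{S+i}=\frac{q-2}qm_S$.

By \eqref{obl}, there are a set $S$ of size $d-3$ and a pair $i,j$ oblique over it. Take $p_S$ as the base, and let $x,y$ be the normalised components of $p_i,p_j$ orthogonal to $\aff p_S$. These are unit vectors in a $4$-dimensional space, and their inner product is non-zero and determined by the base. By Theorem~\ref{pair}, $y$ cuts $x$. Since $q=4$, we have $h(x)=h(y)=2I(x;y)>0$. This contradicts Lemma~\ref{sphere} below.
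\end{proof}

\section{The case of equality on the $3$-sphere}\label{last}

\begin{lemma}\label{sphere}
Let $x,y$ be points of the unit sphere $\mathbb S^3$ such that $y$ cuts $x$, and such that $\alpha=\langle x,y\rangle$ is non-zero and determined by the base. Then it is impossible that $h(x)=h(y)=2I(x;y)>0$.
\end{lemma}

\begin{proof}
Suppose otherwise. Replacing $n$ by a power of $n$ in the definition of $h$, we may assume that $h(x)=h(y)=1$ and $h(x,y)=3/2$. For $z\in\mathbb S^3$ put $\Sigma_z=\{w\in\mathbb S^3:\langle z,w\rangle=\alpha\}$. Since $\alpha\ne0$, a circle lies on at most two of these spheres: its plane must miss the origin, so it confines $z$ to a line.

\smallskip
\textbf{Step 1: circles.} Let $\tau$ be determined by $x$, with $\dim(x\mid\tau,y)\ge1$ and $I(y;\tau)>0$. Take a sample $x'$ of $x$ over $(\tau,y)$, independent of $x$, and put $c=\Sigma_x\cap\Sigma_{x'}$. By \eqref{cost},
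\[h(y\mid x,x')\ge h(y\mid x)-I(x;y)+I(y;\tau)=I(y;\tau)>0.\]
So $c$ is a circle, $c$ and $(x,x')$ determine each other, and $V(y\mid c)=c$.

No variety $W\subseteq\mathbb S^3$ of dimension at most $2$ that is determined by $(\tau,y)$ contains $c$. Indeed, $W$ contains finitely many $2$-spheres and $(\tau,y)$ does not determine $x$, so $\Sigma_x\not\subseteq W$. Then $W\cap\Sigma_x$ contains finitely many circles. The circle $c$ is not one of them, because $(x,y)$ does not determine $x'$.

Let $\sigma$ be any object determined by $\tau$. Over the base $\sigma$, apply Lemma~\ref{phase} to the point $y$ and the object $c$, and denote the outcome by $\rho_t$ and $T'$. By the previous paragraph, $\dim(y\mid c,\rho_t)=1$ implies $\dim(y\mid\sigma,\rho_t)=3$. So $\lambda=3$ and $\mu=1$, and by (ii) the pair $(c,\rho_{T'+\eps})$ determines $y$. Now (i) gives
\begin{equation}\label{rho}
T'\ge h(y\mid c)-O(\eps),\qquad h(y\mid\sigma,\rho_t)=h(y\mid\sigma)-3t+O(\eps).
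\end{equation}

Take $\sigma$ empty, and take samples $y_1,y_2$ of $y$ over $(c,\rho_{T'})$ such that $y,y_1,y_2$ are distinct. These three points determine $c$, and hence $x$. Therefore
\[\tfrac32=h(x,y)\le h(y)+2h(y\mid\rho_{T'})\le3-6h(y\mid c)+O(\eps).\]
Letting $\eps\to0$, we conclude that, for every $\tau$ as above,
\begin{equation}\label{quarter}
I(y;\tau)\le h(y\mid c)\le\tfrac14.
\end{equation}

\smallskip
\textbf{Step 2: the partition for $x$.} Since $h(x\mid y)=1/2$, Lemma~\ref{flag} and \eqref{quarter} show that $\dim(x\mid y)=2$, and hence $\dim(x)=3$. Apply Lemma~\ref{phase} to $x$ and $y$, obtaining $\tau_t$ and $T$, and put $\tau^+=\tau_{T+\eps}$. Then $I(y;\tau_t)\ge t-O(\eps)$. As $y$ cuts $x$, property (ii) gives $\dim(x\mid\tau^+,y)\le1$. We have
\[h(x\mid y,\tau^+)\le\tfrac14-T+O(\eps).\]
Indeed, if that dimension is $0$, this follows from \eqref{quarter} for $\tau_T$. If it is $1$, apply \eqref{quarter} to $(\tau^+,\tau^1)$, where $\tau^1$ is given by Lemma~\ref{flag} over the base $\tau^+$. Adding $h(\tau^+\mid y)\le2T+O(\eps)$, we get $\frac12\le\frac14+T+O(\eps)$. Thus $T\ge\frac14-O(\eps)$.

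Now use Step 1 with $\tau=\tau_T$ and $\sigma=\tau_{1/5}$. Up to errors $O(\eps)$,
\[h(x\mid\sigma)=0.4,\quad h(x,y\mid\sigma)=0.9,\quad h(y\mid\sigma)\le0.8,\quad h(y\mid c)=0.25,\quad h(c\mid\sigma)=0.65.\]
The last value follows from $h(x,y\mid\sigma)-h(y\mid c)\le h(c\mid\sigma)\le h(x\mid\sigma)+h(x\mid\tau)$, since $h(x\mid\tau)=1-3T+O(\eps)$.

\smallskip
\textbf{Step 3: pseudo-segments.} The object $\sigma$ determines a set $X$ of at most $n^{0.4+O(\eps)}$ points which contains $x$, and therefore also $x'$. It also determines a set $\mathcal C\ni c$ of at most $N=n^{2/3}$ circles, each of the form $\Sigma_z\cap\Sigma_{z'}$ with $z,z'\in X$. A surface of bounded complexity contains $O(1)$ of the spheres $\Sigma_z$, and shares $O(1)$ circles with each of the others. So it contains $O(|X|)$ circles of $\mathcal C$, which is less than $N^{2/3}=n^{4/9}$. After a stereographic projection, Theorem~\ref{Z} splits $\mathcal C$ into pseudo-segments with at most $n^{8/9+\eps}$ cuts. We choose this splitting to be determined by $\sigma$.

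Put $t=0.24$. At most $n^{8/9-t+\eps}$ circles receive more than $n^t$ cuts. Since $8/9-t<0.65$, the circle $c$ is not one of them. By \eqref{rho} we have $t\le T'$. Cut $c$ further at the points given by Lemma~\ref{phase}(iii) for $\rho_t$, and let $\gamma$ be the resulting piece that contains $y$. There are at most $n^{t+O(\eps)}$ pieces, and $t<0.25$, so $(c,\gamma)$ does not determine $y$. It does determine $\sigma$ and $\rho_t$.

Take a sample $y'\ne y$ of $y$ over $(c,\gamma)$. The points $y$ and $y'$ lie on one pseudo-segment of $c$. So, together with $\sigma$, they determine $c$, and hence $x$. By \eqref{rho},
\[0.9-O(\eps)\le h(y,y'\mid\sigma)\le h(y\mid\sigma)+h(y\mid\sigma,\rho_t)\le1.6-3t+O(\eps)=0.88+O(\eps).\]
For small $\eps$ this is a contradiction.
\end{proof}

This completes the proof of Proposition~\ref{key}, and with it the proofs of Theorems~\ref{main} and~\ref{stab}.

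\end{document}
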